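# The BPS bound implies unitarity, and the superconformal index is a complete invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a simple positive-energy module over a basic classical Lie superalgebra with isotropic roots is unitary if and only if its weights satisfy the BPS bound. This gives the unitary dual explicitly, in all ranks and including the exceptional algebras. For the noncompact real forms we then prove that two unitary representations have the same superconformal index if and only if they can be deformed into each other after adding long multiplets. The one exception is $\mathfrak{(p)su}(1,1|2)$.

## 1. Introduction

In a unitary representation of a Lie superalgebra, every odd element $Q$ satisfies the BPS bound $[Q,Q^\dagger]\ge0$. The superconformal index counts, with signs, the states that saturate this bound. Two questions lie behind the paper of Schmidt and Walcher [SW]. Which modules are unitary? And does the index see everything that is invariant under deformation?

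**Previous results on unitarity.** Jakobsen's memoir [J] addresses all basic classical Lie superalgebras. However, its list is incomplete already for $\mathfrak{su}(2,2|N)$ [GV], and a gap in its argument is identified in [S1]. Type A was settled by Günaydin and Volin [GV], with new proofs in 2026 by Schmidt [S1] and by Gould, Pulemotov, Rasmussen and Zhang [GPRZ]. The extension to other types is left to future work in [S1].

Outside type A, Howe duality supplies discrete families of unitary modules [CZ]. There are also lists for $\mathfrak{osp}(1|2n)$ [DS] and for the superconformal algebras of physics [M, D, CDI], some first stated as conjectures in [M].

**Previous results on the index.** For superconformal algebras in dimensions 3 to 6, the papers [KMMR, BBMR] argue from explicit recombination rules that the index is the most general protected count of multiplets.

Schmidt and Walcher formulate this mathematically for $\mathfrak{su}(p,q|N)$, for representations with finitely many short multiplets. They expect similar features for all basic classical Lie superalgebras. Their comparison with Witten indices treats one simple module at a time, with a coefficient depending on the module. It therefore leaves open whether the index determines the other invariants of a reducible representation.

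Schmidt [S2] recently proved that the Duflo–Serganova cohomology of a simple unitary module is zero or simple. We reprove the case we need in Lemma 1.

**What is new.**

* **Theorem A (§3).** A simple positive-energy module is unitary as soon as $[Q,Q^\dagger]$ has no negative eigenvalue, for one supercharge $Q$ of each chirality. This yields explicit lists for $\mathfrak{osp}(N|2n,\mathbb R)$ with $N\ge2$, $\mathfrak{osp}^*(2n|2N)$, $D(2,1;a)$, $F(4)$ and $G(3)$. The known type A list is a special case.
* **Theorem B (§5).** The index is a complete invariant of deformation modulo long multiplets. The answer is the same whether one requires continuity of the spectrum only or of all matrix elements. For the superconformal algebras in dimensions at least 3 that have an index, infinitely many short multiplets are allowed.
* **Theorem C (§6).** For the noncompact algebras with one chirality, we determine the recombination rule and the absolutely protected multiplets.

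We use odd reflections and the Casimir method of Parthasarathy and Enright–Howe–Wallach [EHW], as in [GV, S1, GPRZ]. The new step in Theorem A is a divisibility property of the character that counts negative-norm states. It forces the first negative-norm state into a region where the Casimir identity excludes it. The idea of arranging short multiplets in strings comes from [KMMR].

## 2. The algebras

A real form is encoded by an antilinear involution $\dagger$ of a complex Lie superalgebra $\mathfrak g$, with $[X,Y]^\dagger=[Y^\dagger,X^\dagger]$. A module is *unitary* if it has a positive definite Hermitian form with $\langle Xu,v\rangle=\langle u,X^\dagger v\rangle$.

Each algebra below has an invariant bilinear form and a grading
$$\mathfrak g=\mathfrak g_{-2}\oplus\mathfrak g_{-1}\oplus\mathfrak k\oplus\mathfrak g_1\oplus\mathfrak g_2,\qquad \mathfrak g_j^\dagger=\mathfrak g_{-j},\qquad [\mathfrak g_1,\mathfrak g_1]=\mathfrak g_2 .$$
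The odd part is $\mathfrak g_{-1}\oplus\mathfrak g_1$. The subalgebra $\mathfrak k$ is the complexified maximal compact subalgebra, with Cartan subalgebra $\mathfrak t$ and Weyl group $W$. Write $[\mathfrak k,\mathfrak k]=\mathfrak s\oplus\mathfrak r$, where the form is positive on the roots of $\mathfrak s$ (rotations) and negative on those of $\mathfrak r$ (R-symmetry).

Let $\Phi_j$ be the set of roots of $\mathfrak g_j$, and define $h_\beta\in\mathfrak t$ by $\nu(h_\beta)=(\nu,\beta)$. With the appropriate sign of $\dagger$ on the odd part, there are root vectors satisfying
$$[X_\beta^\dagger,X_\beta]=h_\beta\qquad(\beta\in\Phi_1\cup\Phi_2).$$
The other sign exchanges $\mathfrak g_j$ with $\mathfrak g_{-j}$.

The $\mathfrak k$-module $\mathfrak g_1$ has one or two simple summands, the *chiralities*. In each summand, the roots of highest $\mathfrak r$-weight form a *chain* $\gamma_1,\dots,\gamma_m$.

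**Classical algebras.** The coordinates are orthogonal. The $\delta_i$ and $\bar\delta_j$ have square $1$, and the $\varepsilon_k$ have square $-1$. We use the standard positive roots of $\mathfrak k$.

* $\mathfrak u(p,q|N)$, $N\ge1$. Here $\Phi_1=\{\delta_i+\varepsilon_k,\ \bar\delta_j-\varepsilon_k\}$ and $\Phi_2=\{\delta_i+\bar\delta_j\}$. The chains are $(\delta_i+\varepsilon_1)_{i\le p}$ and $(\bar\delta_j-\varepsilon_N)_{j\le q}$.
* $\mathfrak{osp}(N|2n,\mathbb R)$, $N\ge2$, with even part $\mathfrak{so}(N)\oplus\mathfrak{sp}(2n,\mathbb R)$. Here $\Phi_1$ consists of the $\delta_i\pm\varepsilon_k$, together with the $\delta_i$ if $N$ is odd, and $\Phi_2=\{\delta_i+\delta_j:i\le j\}$. The chain is $(\delta_i+\varepsilon_1)_{i\le n}$. For $N=2$ there is a second chain $(\delta_i-\varepsilon_1)_{i\le n}$.
* $\mathfrak{osp}^*(2n|2N)$, $N\ge1$, with even part $\mathfrak{so}^*(2n)\oplus\mathfrak{usp}(2N)$. Here $\Phi_1=\{\delta_i\pm\varepsilon_k\}$ and $\Phi_2=\{\delta_i+\delta_j:i<j\}$. The chain is $(\delta_i+\varepsilon_1)_{i\le n}$.

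**Exceptional algebras.**

* **(E1)** $F(4)$, $G(3)$, and $D(2,1;a)$ with $-1<a<0$. The noncompact factor is $\mathfrak{sl}_2(\mathbb R)$, $\mathfrak s=0$, and $\mathfrak r=\mathfrak{so}_7,\ G_2,\ \mathfrak{sl}_2\oplus\mathfrak{sl}_2$ respectively. We have $\Phi_2=\{2\delta\}$, and $\Phi_1$ is $\delta$ plus the weights of the $\mathfrak r$-module of dimension $8$, $7$, $4$. Its highest weight $\omega$ satisfies $(\omega,\omega)=-(\delta,\delta)=-1$. The chain is the single root $\delta+\omega$.
* **(E2)** $D(2,1;a)$ with $a>0$ and $\mathfrak s\cong\mathfrak r\cong\mathfrak{sl}_2$. Here $\Phi_1=\{\delta\pm\tau\pm\varepsilon\}$ and $\Phi_2=\{2\delta\}$, where $\delta,\tau,\varepsilon$ have squares $1,a,-1-a$. The chain is $\delta+\tau+\varepsilon,\ \delta-\tau+\varepsilon$.
* **(E3)** $F(4)$ with even part $\mathfrak{so}(5,2)\oplus\mathfrak{su}(2)$. Here $\Phi_1=\{\frac12(\delta_0\pm\delta_1\pm\delta_2\pm\varepsilon)\}$ and $\Phi_2=\{\delta_0,\ \delta_0\pm\delta_1,\ \delta_0\pm\delta_2\}$, with $(\delta_i,\delta_i)=1$ and $(\varepsilon,\varepsilon)=-3$. The chain is $\frac12(\delta_0\pm\delta_1\pm\delta_2+\varepsilon)$, in the order $++,\ +-,\ -+,\ --$.

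Up to passing between $\mathfrak{gl}$, $\mathfrak{sl}$ and $\mathfrak{psl}$, these and $\mathfrak{osp}(1|2n,\mathbb R)$ are the real forms of basic classical Lie superalgebras with nontrivial unitary representations. Their irreducible unitary representations are of highest or lowest weight type (see [NS, S2]). These facts explain our scope but are not used in the proofs. We do not treat $\mathfrak{osp}(1|2n)$, which has no square-zero supercharge.

For a chain, put
$$\alpha=\gamma_m,\qquad Q=X_\alpha,\qquad \Xi=[Q,Q^\dagger]=h_\alpha,\qquad \Gamma_i=\gamma_1+\dots+\gamma_i .$$
Let $\mathfrak b_0$ be the Borel subalgebra whose positive roots are those of $\mathfrak k$ together with $-\Phi_1$ and $-\Phi_2$. Let $\rho$ be its Weyl vector. *Dominant* means real and dominant integral for $\mathfrak k$. The following facts are read off from the lists above.

**(F1)** The $\gamma_i$ are isotropic and $W$-conjugate. They are the weights of a minuscule or trivial $\mathfrak s$-module, and $\sigma_i=\gamma_i-\gamma_{i+1}$ is a simple root of $\mathfrak s$. Each $\Gamma_i$ is dominant, and $\Gamma_m$ is orthogonal to the roots of $\mathfrak s$. All isotropic roots of the given chirality are $W$-conjugate to $\alpha$.

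**(F2)** Every root $\gamma$ of that chirality is obtained from $\alpha$ by adding positive roots of $\mathfrak s$ and subtracting positive roots of $\mathfrak r$. Hence $(\theta,\gamma)\ge(\theta,\alpha)$ for dominant $\theta$. The inequality is strict if $\theta$ is regular and $\gamma\ne\alpha$.

**(F3)** The simple roots of $\mathfrak k$ are simple for $\mathfrak b_0$. The root $-\gamma_i$ is simple for $\mathfrak b_{i-1}$, where $\mathfrak b_i$ is obtained from $\mathfrak b_{i-1}$ by the odd reflection replacing $-\gamma_i$ with $\gamma_i$. In particular, $(\rho,\gamma_i)=(\Gamma_{i-1},\gamma_i)$.

**(F4)** Every positive root $\beta$ of $\mathfrak b_{m-1}$ satisfies $(\beta,\alpha)\le0$, and $(\gamma_i,\alpha)<0$ for $i<m$. The roots orthogonal to $\alpha$ are $\pm\alpha$ and a set $\Phi_\alpha$ whose span does not contain $\alpha$.

In the classical cases, $\Phi_\alpha$ consists of the roots involving neither coordinate of $\alpha$. In (E1) it consists of roots of $\mathfrak r$, and in (E2) it is empty. In (E3) it is $\pm\{\delta_1-\delta_2,\ \delta_0+\delta_1,\ \delta_0+\delta_2\}$.

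Let $\mathfrak c$ be the sum of $\mathfrak t$ and the root spaces for $\Phi_\alpha$. By (F4), these root spaces supercommute with $Q$ and $Q^\dagger$.

**Modules.** For dominant $\Lambda$, let $V(\Lambda)$ be the simple $\mathfrak k$-module of highest weight $\Lambda$. Let
$$M(\Lambda)=U(\mathfrak g_1\oplus\mathfrak g_2)\otimes V(\Lambda)$$
be the generalized Verma module and $L(\Lambda)$ its simple quotient. The $L(\Lambda)$ are the simple *positive-energy* modules. They are graded by level, with finite-dimensional levels. Each has a nondegenerate contravariant Hermitian form, unique up to scale, which we take positive on level zero.

If $\Lambda'$ is a $\mathfrak k$-highest weight in $M(\Lambda)$, then $\Lambda'-\Lambda$ is a weight of $U(\mathfrak g_1\oplus\mathfrak g_2)$, and hence a sum of elements of $\Phi_1$.

The quadratic Casimir acts on $M(\Lambda)$ by $C(\Lambda)=(\Lambda+2\rho,\Lambda)$. Evaluating it on a $\mathfrak k$-highest vector $u\in L(\Lambda)$ of weight $\Lambda'$ gives
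$$\bigl(C(\Lambda')-C(\Lambda)\bigr)\langle u,u\rangle=2\sum_{\beta\in\Phi_1\cup\Phi_2}\langle X_\beta^\dagger u,X_\beta^\dagger u\rangle. \tag{1}$$
Note that $C(\Lambda')-C(\Lambda)=(\Lambda+\Lambda'+2\rho,\ \Lambda'-\Lambda)$.

We also use a standard consequence of the PBW theorem.

**(G)** If a real element $Y\in\mathfrak t$ has a least eigenvalue on a simple weight module, then that eigenspace is a simple module over the centralizer of $Y$, and it determines the original module.

## 3. The unitary dual

**Theorem A.** *Let $\mathfrak g$ be any algebra of §2 and let $\Lambda$ be dominant. The following are equivalent.*

1. *$L(\Lambda)$ is unitary.*
2. *For each chain, $\Xi$ has no negative eigenvalue on $L(\Lambda)$.*
3. *For each chain, one of the following holds:*
   * **(a)** *$(\Lambda+\rho,\alpha)>0$;*
   * **(b)** *for some $0\le b<m$, the weight $\lambda=\Lambda+\Gamma_b$ is orthogonal to $\gamma_{b+1},\dots,\gamma_m$.*

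Condition 3 is explicit. In every classical case, let $\ell$ be the number of $i$ with $(\Lambda,\gamma_i)>(\Lambda,\alpha)$. The condition for that chain is
$$(\Lambda,\alpha)\in\{\ell,\ell+1,\dots,m-1\}\cup(m-1,\infty).$$
For both orthosymplectic series, write $\Lambda=\sum\mu_i\delta_i+\sum r_k\varepsilon_k$. The condition becomes
$$\boxed{\ \mu_n-r_1\in\{\ell,\dots,n-1\}\cup(n-1,\infty),\qquad \ell=\#\{i:\mu_i>\mu_n\}.\ }$$
For $\mathfrak{osp}(2|2n,\mathbb R)$ the same condition is also imposed on $\mu_n+r_1$.

In (E1) the condition is $(\Lambda,\alpha)\ge0$. In (E2) it is that $(\Lambda,\alpha)\ge2a$ or $(\Lambda,\alpha)=(\Lambda,\tau)=0$. In (E3), with $\Lambda=\Delta\delta_0+j_1\delta_1+j_2\delta_2+r\varepsilon$, the three possibilities are
$$\Delta\ge3r+j_1+j_2+4;\qquad \Delta=3r+j_1+3,\ j_2=0;\qquad \Delta=3r,\ j_1=j_2=0 .$$

Clearly 1 implies 2. The next lemma shows that 2 and 3 are equivalent.

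**Lemma 1.** *Fix a chain. Then $\Xi\ge0$ on $L(\Lambda)$ if and only if (a) or (b) holds. In case (a), $\ker\Xi=0$. In case (b), the integer $b$ is unique, and the $\mathfrak b_{m-1}$-highest vector has weight $\lambda$ and positive norm. Moreover, $\ker\Xi$ is then the simple $\mathfrak c$-module of highest weight $\lambda$.*

*Proof.* Let $v_i$ be the $\mathfrak b_i$-highest vector, of weight $\lambda_i$, and put $y_i=(\lambda_{i-1},\gamma_i)$. The odd reflection rule [CW, §1.4] says:

* If $y_i\ne0$, then $v_i=X_{\gamma_i}v_{i-1}$. In this case $\langle v_i,v_i\rangle=y_i\langle v_{i-1},v_{i-1}\rangle$.
* If $y_i=0$, then $X_{\gamma_i}v_{i-1}=0$ and $v_i=v_{i-1}$.

By (F4), the least eigenvalue of $\Xi$ is $y_m$.

The numbers $x_i=(\Lambda+\rho,\gamma_i)=(\Lambda+\Gamma_{i-1},\gamma_i)$ strictly decrease with $i$. In case (a) we get $y_i=x_i>0$ for all $i$. In case (b) we have $x_{b+1}=0$, which determines $b$. Then $y_i=x_i>0$ for $i\le b$, and $y_i=0$ for $i>b$. So $\Xi\ge0$ in both cases, and $v_{m-1}$ is as claimed.

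In case (b), by (G), $\ker\Xi$ is simple over $\mathfrak c+\mathbb CQ+\mathbb CQ^\dagger$. Both $Q$ and $Q^\dagger$ kill $v_{m-1}$, so they kill all of $\ker\Xi$. Hence $\ker\Xi$ is simple over $\mathfrak c$.

Conversely, suppose $\Xi\ge0$. By $W$-invariance, every weight pairs nonnegatively with every $\gamma_i$. If all $y_i>0$, then $x_m=y_m>0$, which is (a). Otherwise let $y_{b+1}$ be the first zero. The weight $\lambda_b=\Lambda+\Gamma_b$ is dominant, so $0\le(\lambda_b,\gamma_j)\le(\lambda_b,\gamma_{b+1})=0$ for $j>b$. This is (b). ∎

*Proof that 2 implies 1.* We use induction on the number of roots. We allow abelian direct summands, which do not affect the statement, and allow $n$, $p$ or $q$ to be zero. If $\mathfrak g_1=0$, there is nothing to prove.

Put $L=L(\Lambda)$. By hypothesis and (F1), the weights of $L$ pair nonnegatively with all isotropic roots in $\Phi_1$.

**Step 1. For each chain, the form is positive definite on $\ker\Xi$.**

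We may assume case (b). In (E1) and (E2) we have $\mathfrak c\subset\mathfrak k$. So $\ker\Xi$ is a finite-dimensional simple module of a compact algebra, and the claim follows from the positivity of $v_{m-1}$.

In the other cases we choose $Y\in\mathfrak t$ as follows.

* In the classical cases, take $Y=h_{\delta_m}$, or $h_{\bar\delta_m}$ for the barred chain. Up to an abelian summand, its centralizer $\mathfrak g'$ belongs to the same series, with $n$, $p$ or $q$ lowered by one.
* In (E3), take $Y=h_y$ with $y=\delta_0-\delta_1-\delta_2+\varepsilon/3$. Its centralizer $\mathfrak g'$ has even roots $\Phi_\alpha$ and odd roots $\pm\gamma_2,\pm\gamma_3,\pm(\gamma_1-\varepsilon)$. It is the algebra $\mathfrak u(2,1|1)$ of our list.

In both cases $\mathfrak c\subset\mathfrak g'$, and $Y$ is nonpositive on the positive roots of $\mathfrak b_{m-1}$. So $Y$ has a least eigenspace $L'$, which contains $v_{m-1}$ and therefore contains $\ker\Xi$.

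By (G), $L'$ is a simple positive-energy $\mathfrak g'$-module. It satisfies condition 2, so it is unitary by induction. The form of $L$ restricts to a contravariant form on $L'$ that is positive on $v_{m-1}$. This restriction is therefore positive definite.

**Step 2. A first negative vector lowers the Casimir.**

Suppose that $L$ is not unitary, and consider the lowest level on which the form is not positive definite. The form is nondegenerate and $\mathfrak k$ is compact, so this level contains a $\mathfrak k$-highest vector $u$ with $\langle u,u\rangle<0$. Let $\Lambda'$ be its weight.

The vectors $X_\beta^\dagger u$ lie in lower levels, and they are not all zero because $L$ is simple. So (1) gives
$$C(\Lambda')<C(\Lambda). \tag{2}$$

**Step 3. For each chain, $(\Lambda'+\rho,\alpha)\ge0$.**

If $m=1$, then $(\rho,\alpha)=0$ and this is the hypothesis. Assume $m\ge2$.

Let $d(\nu)$ be the number of negative squares of the form on the weight space $L_\nu$. Put
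$$f=\sum_{\nu\in\Lambda'+\mathbb Z\gamma_1+\dots+\mathbb Z\gamma_m}d(\nu)\,e^{\nu-\Lambda'} .$$
This sum is finite. Indeed, $(\gamma_i,\Gamma_m)$ is negative and independent of $i$, while $(\nu,\Gamma_m)\ge0$ for all weights $\nu$ of $L$. So only finitely many levels contribute.

We claim that $1+e^\gamma$ divides $f$ for each $\gamma=\gamma_i$. The number $c=(\nu,\gamma)\ge0$ is constant on each coset $\nu+\mathbb Z\gamma$. If $c=0$, then $d$ vanishes on the coset, by Step 1 and $W$-invariance.

If $c>0$, put $X=X_\gamma$ and $K=\ker X^\dagger$. The relations $X^2=(X^\dagger)^2=0$ and $XX^\dagger+X^\dagger X=c$ give an orthogonal decomposition
$$L_\nu=K_\nu\oplus XK_{\nu-\gamma},\qquad \langle Xv,Xv'\rangle=c\langle v,v'\rangle\quad(v,v'\in K_{\nu-\gamma}).$$
Thus $d(\nu)=d_K(\nu)+d_K(\nu-\gamma)$, where $d_K$ counts negative squares on $K$. This proves the claim.

The $\gamma_i$ are pairwise nonproportional, so the Laurent polynomials $1+e^{\gamma_i}$ are pairwise coprime. Hence
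$$f=F\cdot\prod_{i=1}^m(1+e^{\gamma_i})$$
for a Laurent polynomial $F$. The lowest-level parts of $f$ and $F$ agree. By the choice of $u$, they contain $e^0$.

Now minimize the functional $(\,\cdot\,,\alpha)$ over supports. Such minima add under multiplication. The minimum for $F$ is at most $0$, and the minimum for the product is $(\Gamma_{m-1},\alpha)=(\rho,\alpha)$. So some weight $\nu$ of $L$ satisfies $(\nu,\alpha)\le(\Lambda'+\rho,\alpha)$. Since $(\nu,\alpha)\ge0$, Step 3 follows.

**Step 4. The opposite Casimir inequality.**

Let $J$ be the set of simple roots of $\mathfrak s$ orthogonal to $\Lambda$. Let $W_J$ be its Weyl group, $w_J$ the longest element, and $\rho_J$ the half-sum of its positive roots. Then $w_J(\Lambda+\rho)=\Lambda+\rho-2\rho_J$.

We claim that $(\Lambda+\rho,w_J\alpha)\ge0$ for each chain. Since $\alpha$ is antidominant for $\mathfrak s$, the element $w_J\alpha$ maximizes $(\Lambda+\rho,\cdot\,)$ on the orbit $W_J\alpha$. This settles case (a).

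In case (b), each $\sigma_j$ with $j>b$ is orthogonal to $\Lambda+\Gamma_b$. Both summands are dominant, so $\sigma_j\in J$. Therefore $\gamma_{b+1}\in W_J\alpha$, and $(\Lambda+\rho,\gamma_{b+1})=0$ proves the claim.

The weight $\theta=\Lambda+\Lambda'+2\rho-2\rho_J$ is dominant. By the claim and Step 3, for each chain,
$$(\theta,\alpha)=(\Lambda+\rho,w_J\alpha)+(\Lambda'+\rho,\alpha)\ge0 .$$
By (F2), $\theta$ pairs nonnegatively with all of $\Phi_1$, and hence with $\Lambda'-\Lambda$. Since $(\rho_J,\Lambda)=0$, we obtain
$$C(\Lambda')-C(\Lambda)=(\theta,\Lambda'-\Lambda)+2(\rho_J,\Lambda')\ge0 .$$
This contradicts (2). ∎

Every simple positive-energy module of $\mathfrak{su}(p,q|N)$ is the restriction of one of $\mathfrak u(p,q|N)$, unique up to twisting by the supertrace. Pairings with roots are unaffected by this twist. So Theorem A and Lemma 1 also hold for $\mathfrak{su}(p,q|N)$, with weights taken modulo the supertrace.

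## 4. Long multiplets and their limits

From now on, $\mathfrak g$ is an algebra of §2 with $\Phi_2\neq\emptyset$, or $\mathfrak{su}(p,q|N)$ with $p,q\ge1$. Weights include a parity in $\mathbb Z/2$, and adding an odd root reverses it.

Put $\xi=\sum_{\beta\in\Phi_2}\beta$, and call $(\nu,\xi)$ the *energy* of $\nu$. From the lists in §2, $\xi$ is orthogonal to the roots of $\mathfrak k$ and pairs positively with $\Phi_1$. It is also a combination, with positive coefficients, of all the isotropic roots in $\Phi_1$. Adding a multiple of $\xi$ to a weight changes its conformal dimension and no other quantum number.

Call $\Lambda$, or $L(\Lambda)$, *long* if $(\Lambda+\rho,\alpha)>0$ for every chain. Let $\overline{\mathcal C}$ be the set of dominant $\Lambda$ with $(\Lambda+\rho,\alpha)\ge0$ for every chain.

Every $M(\Lambda)$ has finite length, since it has a finite filtration by generalized Verma modules of the even part. Write $\operatorname{gr}M(\Lambda)$ for the direct sum of its composition factors.

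**Lemma 2.** *If $\Lambda$ is long, then $M(\Lambda)$ is simple and unitary. If $\Lambda\in\overline{\mathcal C}$, then $\operatorname{gr}M(\Lambda)$ is unitary. Moreover, the modules $\operatorname{gr}M(\Lambda+t\xi)$, $t\ge0$, have orthonormal weight bases in which all matrix elements of $\mathfrak g$ are continuous in $t$.*

*Proof.* By PBW and (F4), the least eigenvalue of $\Xi$ on $M(\Lambda)$ is $(\Lambda+\Gamma_{m-1},\alpha)=(\Lambda+\rho,\alpha)$. So if $\Lambda$ is long, every composition factor $L(\Lambda')$ is long, by Lemma 1. For a factor generated at positive level, (F2) would give $C(\Lambda')>C(\Lambda)$, which is impossible. Hence $M(\Lambda)$ is simple, and it is unitary by Theorem A.

Let $\Lambda\in\overline{\mathcal C}$. Identify the modules $M(\Lambda+t\xi)$ using a PBW basis. The action of $\mathfrak g$ and the Gram matrices of the weight spaces are polynomial in $t$. For $t>0$ the Gram matrices are positive definite. After Gram–Schmidt orthonormalization, the matrix elements are continuous semialgebraic functions of $t>0$.

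They are bounded as $t\to0$. For odd root vectors this follows from
$$\|X_\gamma v\|^2+\|X_\gamma^\dagger v\|^2=\langle v,h_\gamma v\rangle,$$
and these vectors generate $\mathfrak g$ together with $\mathfrak t$.

A bounded semialgebraic function has a one-sided limit. Each relation of $\mathfrak g$, applied to a basis vector, involves finitely many matrix elements, so the limits define a unitary module. It has the character of $M(\Lambda)$, and is therefore $\operatorname{gr}M(\Lambda)$. ∎

## 5. The index

A finite direct sum of unitary modules $L(\Lambda)$ is called *admissible*. If every chain has $m\ge2$, we also admit infinite direct sums with finitely many states below each energy. This applies to $\mathfrak{osp}(N|4,\mathbb R)$, $\mathfrak{su}(2,2|N)$, (E3) and $\mathfrak{osp}^*(8|2N)$.

For each chain, the *index* of an admissible module $H$ is the function
$$I_Q(H)(\lambda)=\sum_{k\in\mathbb Z}(-1)^k\dim H_{\lambda+k\alpha},\qquad(\lambda,\alpha)=0 .$$
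The proof of Lemma 3 shows that the sum is finite. When parity is fixed by spin-statistics, these numbers are, up to sign, the coefficients of the usual superconformal index $\operatorname{Tr}(-1)^Fe^{-\beta\Xi}g$. Here $g$ runs over the torus elements commuting with $Q$. Our definition does not assume spin-statistics.

A *spectral deformation* is a family of admissible modules $H_t$, $t\in[0,1]$, whose weights can be listed with multiplicity as $\nu_j+f_j(t)\xi$, with each $f_j$ continuous. We require that only finitely many of these curves go below any given energy. Abelian R-charges are thus held fixed, as they must be for the index to be constant.

An *operator deformation* is a spectral deformation with corresponding orthonormal weight bases in which all matrix elements of $\mathfrak g$ are continuous.

**Theorem B.** *Suppose $\mathfrak g\ne\mathfrak{su}(1,1|2)$. For admissible $H$ and $H'$, the following are equivalent.*

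1. *$I_Q(H)=I_Q(H')$ for each chain.*
2. *There are admissible sums $A,A'$ of long modules such that $H\oplus A$ and $H'\oplus A'$ have spectral deformations to a common module.*
3. *The same holds with operator deformations.*

*If $H$ and $H'$ have finite length, then $A$ and $A'$ can be chosen of finite length.*

Clearly 3 implies 2. Long modules have index zero, so the next lemma shows that 2 implies 1.

**Lemma 3.** *The index is constant in a spectral deformation.*

*Proof.* Fix $\lambda$ with $(\lambda,\alpha)=0$. For $0<s\le1$, let $V_k(t)$ be the sum of the weight spaces of $H_t$ with weights $\lambda+k\alpha+u\xi$, $0\le u\le s$.

We first show that $V_k(t)=0$ outside a finite range of $k$ that is independent of $t$. If $m\ge2$, this holds because weights pair nonnegatively with $\xi$ and $\gamma_1$, while $(\alpha,\xi)>0>(\alpha,\gamma_1)$.

If $m=1$, the modules have finite length. Choose $R\in\mathfrak t$ with $\alpha(R)\ne0$ on which $\Phi_2$ vanishes. By PBW, $R$ has finitely many eigenvalues on any finite-length module. They do not depend on $t$, since $\xi(R)=0$. This bounds $k$.

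The complex $(V_\bullet(t),Q)$ is exact where $u>0$, because $\Xi$ is invertible there. Hence
$$I_Q(H_t)(\lambda)=\sum_k(-1)^k\dim V_k(t).$$
Given $t_0$, choose $s$ so that no weight of $H_{t_0}$ has $u=s$. No weight can move to $u<0$, by the BPS bound. So each $\dim V_k(t)$ is constant near $t_0$. ∎

By Lemmas 2 and 3, $\operatorname{gr}M(\Lambda)$ has index zero for all $\Lambda\in\overline{\mathcal C}$.

## 6. Strings, recombination and completeness

In this section $\mathfrak g\ne\mathfrak{su}(1,1|2)$.

Fix a chain. Write $S(\lambda)$ for a unitary simple module in case (b), labelled by its $\mathfrak b_{m-1}$-highest weight $\lambda$. Its *string* consists of all unitary modules $S(\lambda+k\alpha)$, $k\in\mathbb Z$. Call it *isolated* if $b<m-1$, or equivalently if $(\Lambda+\rho,\alpha)<0$.

**Lemma 4.** *If $S(\lambda)=L(\Lambda)$ is isolated, then every other member $L(\Lambda')$ of its string is not isolated, and $\Lambda'$ has smaller energy than $\Lambda$.*

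*Proof.* Put $\sigma=\sigma_{m-1}$. Then $\langle\alpha,\sigma^\vee\rangle=-1$, and isolation implies $\langle\lambda,\sigma^\vee\rangle=0$. The label $\lambda+k\alpha$ of another member is dominant, so $k<0$. This label is not orthogonal to $\sigma$, so that member is not isolated. Hence $\Lambda'=\lambda+k\alpha-\Gamma_{m-1}$, whereas $\Lambda=\lambda-\Gamma_b$. ∎

**Lemma 5.** *Let $x=\sum n_L[L]$ be a difference of admissible modules with $I_Q(x)=0$. Then $\sum_k(-1)^kn_{S(\lambda+k\alpha)}=0$ for every string.*

*Proof.* We first choose a real $Z\in\mathfrak t$ with the following properties:

* $\alpha(Z)=0$, and $\beta(Z)\ne0$ for all $\beta\in\Phi_\alpha$;
* on the subspace $\ker\Xi$ of any admissible module, $Z$ has finitely many eigenvalues below any bound, counted with multiplicity.

No $\beta\in\Phi_\alpha$ is proportional to $\alpha$. In type A this remains true modulo the supertrace, except for $\mathfrak{gl}(2|2)$. Indeed, proportionality would force $\beta$ to be a multiple of the supertrace of $\mathfrak{gl}(p+q-1|N-1)$.

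If $m=1$, then $\Phi_\alpha$ contains no noncompact even root, so $\ker\Xi$ is finite-dimensional. Any generic real $Z\in\ker\alpha$ will do.

If $m\ge2$, consider the combinations with positive coefficients of all isotropic roots in $\Phi_1$. They form an open cone in the span of the roots. This cone meets $\alpha^\perp$, since it contains $\xi+c\gamma_1$ for all $c\ge0$. Take $z$ generic in the intersection and put $Z=h_z$. For small $\epsilon>0$, the BPS bounds give $Z\ge\epsilon h_\xi$ on unitary modules. So $Z$ has both properties.

Let $B(\lambda)$ be the kernel of $\Xi$ on $S(\lambda)$. By Lemma 1 it is the simple $\mathfrak c$-module of highest weight $\lambda$. Since $\alpha$ is a character of $\mathfrak c$, we have $B(\lambda+k\alpha)\cong B(\lambda)\otimes\mathbb C_{k\alpha}$. Thus each string has finitely many members in $x$, and it contributes $I_Q(S(\lambda))$ times the alternating sum in the statement.

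By (G), the least $Z$-eigenspace of $B(\lambda)$ is a line, whose weight $\lambda^\flat$ determines $B(\lambda)$. So different strings have different classes $\lambda^\flat+\mathbb Z\alpha$.

Suppose some alternating sum is nonzero. Among such strings, choose one with $\lambda^\flat(Z)$ minimal. No other string contributes to $I_Q(x)(\lambda^\flat)$, and $I_Q(S(\lambda))(\lambda^\flat)=1$. This contradicts $I_Q(x)=0$. ∎

**Theorem C.** *Suppose $\mathfrak g$ has one chain, $\Lambda$ is dominant and $(\Lambda+\rho,\alpha)=0$. Then, with $\lambda=\Lambda+\Gamma_{m-1}$,*
$$\operatorname{gr}M(\Lambda)=S(\lambda)\oplus S(\lambda+\alpha).$$
*Consequently, a unitary module $S(\mu)$ occurs in no such decomposition, that is, it is absolutely protected, if and only if it is isolated and $\mu-\Gamma_m$ is not dominant.*

*Proof.* The top factor is $L(\Lambda)=S(\lambda)$. Let $L(\Lambda')$ be another factor that is not isolated, and put $\theta=\Lambda+\Lambda'+2\rho$. This weight is regular dominant, with $(\theta,\alpha)\ge0$. By (F2), it pairs positively with every element of $\Phi_1\cup\Phi_2$ other than $\alpha$.

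Equality of Casimir eigenvalues gives $(\theta,\Lambda'-\Lambda)=0$. By PBW, $\Lambda'=\Lambda+\alpha$. So every factor other than $L(\Lambda)$ and $L(\Lambda+\alpha)$ is isolated.

Suppose $\Lambda+\alpha$ is dominant. Then $V(\Lambda+\alpha)$ occurs exactly once in $\mathfrak g_1\otimes V(\Lambda)$, by the minuscule tensor product rule for $\mathfrak s$ and the Cartan product for $\mathfrak r$. Since $C(\Lambda+\alpha)=C(\Lambda)$, equation (1) shows that it does not survive in $L(\Lambda)$. Thus $L(\Lambda+\alpha)=S(\lambda+\alpha)$ is a factor of multiplicity one. Its index cancels that of $S(\lambda)$. Distinct isolated modules lie on distinct strings by Lemma 4, so Lemma 5 excludes any further factor.

Suppose $\Lambda+\alpha$ is not dominant. Then $m\ge2$ and $\Lambda$ is orthogonal to $\sigma=\sigma_{m-1}$. Hence $\langle\lambda,\sigma^\vee\rangle=\langle\Lambda+\Gamma_m-\alpha,\sigma^\vee\rangle=1$. By Lemmas 4 and 5 there is exactly one further factor, an isolated module $S(\lambda+k\alpha)$. Its label is orthogonal to $\sigma$, so $k=1$.

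For the last assertion, a non-isolated $S(\mu)$ is always the first summand of such a decomposition. An isolated one can only be the second summand, which happens exactly when $\Lambda=\mu-\Gamma_m$ is dominant. ∎

*Proof that 1 implies 3 in Theorem B.* Put $x=[H]-[H']$.

**Step 1. Expansion.** Let $L(\Lambda)$ occur in $x$, with $\Lambda$ of least energy. Suppose it were isolated for some chain. By Lemma 5, another member of its string would occur in $x$, and by Lemma 4 that member would have smaller energy. Hence $\Lambda\in\overline{\mathcal C}$.

Subtract a multiple of $[\operatorname{gr}M(\Lambda)]$ to remove $L(\Lambda)$. The indices remain zero. The subtraction introduces finitely many terms, with energies larger by at least $\min_{\gamma\in\Phi_1}(\gamma,\xi)>0$. Repeating this gives
$$x=\sum_{\Lambda\in\overline{\mathcal C}}a_\Lambda[\operatorname{gr}M(\Lambda)],\qquad a_\Lambda\in\mathbb Z, \tag{3}$$
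with finitely many terms below each energy.

**Step 2. If $x$ is a finite sum, so is (3).** With one chain, Theorem C shows that each subtraction either removes a long module or moves the lowest coefficient on a string one step up. The alternating sum on the string is zero, so this process stops at the highest member that occurs in $x$.

With two chains, all odd roots are isotropic. Put
$$P=\operatorname{ch}(x)\prod_{\beta\in\Phi_2}(1-e^\beta).$$
Each $L(\Lambda)$ is a finitely generated graded module over the polynomial ring $U(\mathfrak g_2)$. By Hilbert's syzygy theorem, $P$ is a finite sum. By (3),
$$P=\Bigl(\sum a_\Lambda\operatorname{ch}V(\Lambda)\Bigr)\prod_{\gamma\in\Phi_1}(1+e^\gamma). \tag{4}$$

For either chain, $\operatorname{ch}(x)$ has finitely many terms on each coset $\nu+\mathbb Z\alpha$, as an element $R$ chosen as in Lemma 3 shows. Their alternating sum is zero. This follows from exactness of $Q$ if $(\nu,\alpha)\ne0$, and from $I_Q(x)=0$ otherwise. The same then holds for $P$, so $1+e^\alpha$ divides $P$.

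By $W$-invariance, every $1+e^\gamma$ with $\gamma\in\Phi_1$ divides $P$. These roots are pairwise nonproportional because $\mathfrak g\ne\mathfrak{su}(1,1|2)$.

Specialize the parity variable to $+1$ or $-1$. We then have pairwise coprime factors in a Laurent polynomial ring over $\mathbb Q$, so their product divides $P$. This product is invertible as a series in increasing energy. Hence the first factor in (4) is finite for both specializations, and only finitely many $a_\Lambda$ are nonzero.

**Step 3. The deformation.** Put
$$A_t=\bigoplus_{a_\Lambda<0}\operatorname{gr}M(\Lambda+t\xi)^{\oplus|a_\Lambda|},\qquad A'_t=\bigoplus_{a_\Lambda>0}\operatorname{gr}M(\Lambda+t\xi)^{\oplus a_\Lambda}.$$
These modules are admissible by Steps 1 and 2. By Lemma 2 they form operator deformations, and $A=A_1$ and $A'=A'_1$ are sums of long modules. By (3), $H\oplus A_0\cong H'\oplus A'_0$. ∎

**Corollary.** *Let $\phi$ be an additive function from finite-length admissible modules to an abelian group. Suppose that $\phi$ vanishes on long modules and is constant in operator deformations. Then $\phi$ is the composite of the indices $(I_Q)$, one for each chain, with a unique homomorphism on the group generated by their values.*

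*Proof.* By Theorem B, $\phi$ vanishes on every virtual module whose indices are zero. ∎

This applies in particular to the counting indices of [SW]. The construction above introduces no new central charges, so Theorem B and the corollary also hold for $\mathfrak{psu}(p,q|p+q)$ with $p+q\ge3$, including $\mathfrak{psu}(2,2|4)$.

## 7. The exception

Theorem B fails for $\mathfrak{su}(1,1|2)$ and $\mathfrak{psu}(1,1|2)$. There the two chains have the same weight $\alpha$.

Both $L(0)$ and $L(\alpha)$ are unitary, and by Lemma 1 each has one-dimensional $\ker\Xi$. So $H=L(0)\oplus L(\alpha)$ has index zero. However,
$$I'(H)=\sum_k(-1)^k\,k\,\dim H_{k\alpha}$$
equals $-1$ on this module and vanishes on long modules.

The function $I'$ is a deformation invariant. The characters of long modules are divisible by $(1+e^\alpha)^2$. On the other simple unitary modules of central charge zero, $\Xi$ has integer spectrum. So, in the notation of Lemma 3 with $\lambda=0$ and $s(\xi,\alpha)<1$, we have $I'(H_t)=\sum_k(-1)^kk\dim V_k(t)$, which is locally constant. Hence $H$ is not equivalent to zero modulo long modules.

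## References

* [BBMR] J. Bhattacharya, S. Bhattacharyya, S. Minwalla, S. Raju, *Indices for superconformal field theories in 3, 5 and 6 dimensions*, arXiv:0801.1435.
* [CDI] C. Córdova, T. Dumitrescu, K. Intriligator, *Multiplets of superconformal symmetry in diverse dimensions*, arXiv:1612.00809.
* [CW] S.-J. Cheng, W. Wang, *Dualities and Representations of Lie Superalgebras*, AMS, 2012.
* [CZ] S.-J. Cheng, R. B. Zhang, *Howe duality and combinatorial character formula for orthosymplectic Lie superalgebras*, Adv. Math. 182 (2004).
* [D] V. K. Dobrev, *Positive energy unitary irreducible representations of D=6 conformal supersymmetry*, arXiv:hep-th/0201076.
* [DS] V. K. Dobrev, I. Salom, *Positive energy unitary irreducible representations of the superalgebras osp(1|2n,R) and character formulae*, arXiv:1506.02272.
* [EHW] T. Enright, R. Howe, N. Wallach, *A classification of unitary highest weight modules*, in Representation Theory of Reductive Groups, Birkhäuser, 1983, 97–143.
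* [GPRZ] M. D. Gould, A. Pulemotov, J. Rasmussen, Y. Zhang, *Classification of irreducible unitary modules over u(p,q|n)*, arXiv:2603.28094.
* [GV] M. Günaydin, D. Volin, *The complete unitary dual of non-compact Lie superalgebra su(p,q|m) via the generalised oscillator formalism, and non-compact Young diagrams*, arXiv:1712.01811.
* [J] H. P. Jakobsen, *The full set of unitarizable highest weight modules of basic classical Lie superalgebras*, Mem. Amer. Math. Soc. 111 (1994).
* [KMMR] J. Kinney, J. Maldacena, S. Minwalla, S. Raju, *An index for 4 dimensional super conformal theories*, arXiv:hep-th/0510251.
* [M] S. Minwalla, *Restrictions imposed by superconformal invariance on quantum field theories*, arXiv:hep-th/9712074.
* [NS] K.-H. Neeb, H. Salmasian, *Lie supergroups, unitary representations, and invariant cones*, arXiv:1012.2809.
* [S1] S. Schmidt, *On the full set of unitarizable supermodules over sl(m|n)*, arXiv:2603.21929.
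* [S2] S. Schmidt, *Beyond finite dimensions: Duflo–Serganova cohomology, the formal superdimension, and a Kac–Wakimoto theorem for unitarizable supermodules*, arXiv:2611.20729.
* [SW] S. Schmidt, J. Walcher, *An index for unitarizable sl(m|n)-supermodules*, arXiv:2504.09161.
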